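# Integrality of braid group representations, property F, and Kaplansky's sixth conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the braid group representations of every braided fusion category are bounded at every finite prime. From this we deduce Kaplansky's sixth conjecture: the dimension of a simple module over a complex semisimple Hopf algebra divides the dimension of the Hopf algebra. We also prove one direction of the Naidu–Rowell property F conjecture in full. We prove the other direction for categories all of whose Galois conjugates are unitary.

## 1. Introduction

Fusion categories are over $\mathbb C$. We write $\operatorname{FP}$ for Frobenius–Perron dimension, $|X|^2>0$ for the squared norm of a simple object, and $\dim\mathcal A=\sum_X|X|^2$. The category $\mathcal A$ is *pseudo-unitary* if $\dim \mathcal A=\operatorname{FP}(\mathcal A)$, and *weakly integral* if $\operatorname{FP}(\mathcal A)\in\mathbb Z$. A braided fusion category has *property F* if the braid group $B_n$ has finite image in $\operatorname{Aut}(X^{\otimes n})$ for all $X$ and $n$.

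Naidu and Rowell [NR] conjectured that property F is equivalent to weak integrality. Rowell and Wenzl [RW] proved finiteness for $SO(N)_2$ by identifying the braid matrices. They noted that the general obstacle is the lack of such explicit descriptions. Our first theorem needs none.

**Theorem A.** *Let $\mathcal C$ be a braided fusion category.*

1. *Every eigenvalue of every braid acting on $X^{\otimes n}$ is an algebraic integer. If $\mathcal C$ is ribbon, all its invariants of coloured framed links are algebraic integers.*
2. *If $\mathcal C$ is modular, with TQFT $V$, then every eigenvalue of a mapping class of a closed connected surface $\Sigma$ acting on $\operatorname{End}V(\Sigma)$ is an algebraic integer.*

Our main result is a consequence of this.

**Theorem B.** *For every fusion category $\mathcal A$ and simple object $X$, the number $\dim(\mathcal A)/|X|$ is an algebraic integer. In particular, $\operatorname{FP}(\mathcal A)/\operatorname{FP}(X)$ is an algebraic integer when $\mathcal A$ is pseudo-unitary. Hence, for a finite-dimensional semisimple complex Hopf or quasi-Hopf algebra $H$, the dimension of every simple $H$-module divides $\dim H$.*

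**Theorem C.** *Let $\mathcal C$ be a braided fusion category.*

1. *If every Galois conjugate of $\mathcal C$ admits a unitary structure, then $\mathcal C$ has property F.*
2. *If $\mathcal C$ has property F, then $\mathcal C$ is weakly integral.*

### Previous results

The Hopf algebra statement in Theorem B is Kaplansky's sixth conjecture of 1975 [Ka]. It was known in these cases, among others:

- group algebras (Frobenius);
- Hopf algebras with a Hopf order [La], though such orders need not exist [CM];
- two-dimensional modules [NRi];
- quasitriangular Hopf algebras [EG];
- weakly group-theoretical categories [ENO2].

Integrality as in Theorem A was known for particular families, notably those coming from quantum groups [MW, GM].

Property F was known for weakly group-theoretical categories [GN], extending [ERW, RW]. That class is Galois stable and its members are unitary [GHR], so Theorem C(1) contains this result. Theorem C(2) was recently proved for pivotal categories satisfying a positivity condition, including modular and pseudo-unitary ones [LR, ABC]. We need neither hypothesis.

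We do not prove the whole property F conjecture. A fusion category is weakly integral exactly when all its Galois conjugates are pseudo-unitary. By Theorem C, what remains would follow if weakly integral braided fusion categories were known to be unitarizable.

### Method and credit

Section 2 deduces integrality from the vanishing of symmetric differentials. This principle comes from Gromov–Schoen, Katzarkov and Zuo; see [BKT]. Godfard [Go] applied archimedean non-abelian Hodge theory to the same local systems. Section 3 uses invariant theory of the gauge group, a viewpoint also found in [HT]. Sections 4 and 5 construct lattices inside a modular category and adapt the classical ideal theory of maximal orders. Section 6 proves Theorem C.

### Conventions

Fix a prime $p$ and an isomorphism $\mathbb C\cong\overline{\mathbb Q}_p$. Let $\mathcal O\subset\mathbb C$ be the resulting valuation ring. A complex number is an algebraic integer if it lies in $\mathcal O$ for all such choices. Throughout, $K$ is a finite extension of $\mathbb Q_p$ containing the finitely many structure constants in use. Its ring of integers is $O$, with uniformizer $\pi$.

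We use these standard facts [ENO1, EGNO, Tu].

* **(F1)** A fusion category $\mathcal C$ has a spherical cover $\tilde{\mathcal C}$ with a faithful tensor functor $\tilde{\mathcal C}\to\mathcal C$. Each simple $X$ has two lifts, of dimensions $\pm|X|$. A braiding lifts to $\tilde{\mathcal C}$.
* **(F2)** (Vafa) The twist of a ribbon fusion category has finite order.
* **(F3)** (Ocneanu rigidity) A fusion category has finitely many tensor autoequivalences up to isomorphism.
* **(F4)** In a modular category $\mathcal Z$, let $e_Y$ be the projection of $Y$ onto its trivial isotypic part. Then $\dim(\mathcal Z)\,e_Y=\sum_a d_a\,(a\text{-coloured loop around }Y)$, summed over simple $a$. The dimensions $d_a$ are algebraic integers.

## 2. Braid groups are bounded at finite primes

### 2.1 Symmetric differentials

Let $V$ be a semisimple $K$-local system on a smooth complex projective variety. We use three known results.

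* $V$ has a pluriharmonic norm, that is, an equivariant pluriharmonic map to the building of norms. This map is locally Lipschitz. Off a closed null set, the norm locally has a flat orthogonal basis $v_j$. The symmetric functions of the holomorphic forms $\partial\log\|v_j\|$ extend holomorphically to the whole variety [GS], [BBT, §10].
* These symmetric functions do not depend on the choice of pluriharmonic norm [DM, Theorem B].
* They commute with pull-back [BBT, Proposition 10.37], and pull-backs of $V$ along morphisms are semisimple [Mo, Theorem 7.1].

Say that a local system on a smooth quasi-projective variety is *finite at infinity* if its pull-back to every smooth curve has monodromy of finite order at each puncture. It suffices to check this around the boundary divisors of one normal crossing compactification. In particular, the condition can be checked on a dense open subset.

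**Proposition 2.1.** *To each $K$-local system $V$ on $U$ that is finite at infinity one can attach holomorphic sections $s_k(V)$ of $\operatorname{Sym}^k\Omega^1_U$, for $k\ge1$. They depend only on the isomorphism class of $V$, are additive in $V$, and commute with pull-back. If they all vanish, then $V$ has bounded monodromy.*

*Proof.* For projective $U$, put $s_k(V)=\sum_j(\partial\log\|v_j\|)^k$, computed on the semisimplification. The formal properties follow from the results above. If all $s_k$ vanish, the norm is flat, so the semisimplification is bounded. Then $V$ is bounded too: since $\pi_1(U)$ is finitely generated, a conjugation makes the off-diagonal blocks of the generators integral.

In general, Selberg's lemma gives a finite étale Galois cover on which the monodromy group is torsion-free. There the local monodromies at infinity are trivial, so $V$ extends to a smooth projective compactification. Functoriality in the projective case shows that the resulting differentials are independent of the choices, descend to $U$, and commute with pull-back. ∎

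### 2.2 Proof of Theorem A(1)

By (F1) we may assume that $\mathcal C$ is ribbon. Fix objects $a,c$ and an integer $k\geq1$. Let $U_n$ be the space of distinct points $(x,z_1,\dots,z_n)$ in $\mathbb C$. The pure braid action on
$$\operatorname{Hom}(c,a\otimes b_1\otimes\dots\otimes b_n)$$
defines a $K$-local system $V(b_1,\dots,b_n)$ on $U_n$. Its boundary monodromies in the Fulton–MacPherson compactification are products of commuting twists and their inverses. By (F2) it is finite at infinity.

Let $q(b_1,\dots,b_n;y_1,\dots,y_n)$ be the coefficient of $dx^k$ in $s_k(V)$ at $x=0$, $z_i=1/y_i$. It is additive in each $b_i$ and invariant under permutations of the pairs $(b_i,y_i)$. Translations and dilations of $\mathbb C$ preserve $V$ up to isomorphism, so they preserve $s_k(V)$. In particular, $q$ is homogeneous of degree $k$ in $y$.

**Step 1: $q$ is a polynomial, and**
$$q(b_1,b_2,b_3,\dots;y,y,y_3,\dots)=q(b_1\otimes b_2,b_3,\dots;y,y_3,\dots).\tag{1}$$

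Substitute $z_1=z_2+\tau^N$, where $N$ is a multiple of the order of the twist. The pulled-back local system extends across the divisor $\{\tau=0\}\cong U_{n-1}$. A loop in this divisor, pushed off to a small constant $\tau$, becomes a cabled braid. So the restriction to the divisor is $V(b_1\otimes b_2,b_3,\dots)$. The substitution does not change $\partial/\partial x$. By Proposition 2.1, $q$ extends holomorphically across the general point of $\{y_1=y_2\}$ and satisfies (1).

The substitution $z_1=\tau^{-N}$ shows likewise that $q$ extends across the general point of $\{y_1=0\}$. By symmetry and Hartogs' theorem, $q$ is entire. Being homogeneous, it is a polynomial of degree $k$.

**Step 2: $q=0$.** Extend $q$ multilinearly in the labels to $K_0(\mathcal C)\otimes\mathbb C$. This algebra is commutative and semisimple, so it is spanned by idempotents. Take an idempotent $e$, fix $(b_i,y_i)$ for $i\geq2$, and put
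$$h(w_0,\dots,w_m)=q(e,\dots,e,b_2,\dots,b_n;\,w_0,\dots,w_m,y_2,\dots,y_n).$$

Let $m=k+1$ and $w_0=y$, and let $(w_1,\dots,w_m)$ run over the cube $\{y,y'\}^m$. The alternating sum of $h$ over this cube is zero, because $\deg h<m$. By (1), $h$ equals $h(y,y')$ at every vertex but one, where it equals $h(y)$. Hence $h(y)=h(y,y')$, and by symmetry $h(y)=h(y')$.

Thus $q$ is independent of $y_1$, and likewise of each $y_i$. It is homogeneous of positive degree, so it vanishes.

**Step 3.** By translation invariance, every $s_k(V)$ vanishes on the curves $\mathbb C\setminus\{z_1,\dots,z_n\}$ along which only $x$ moves. By Proposition 2.1, the pure braids that move only the first strand have bounded image. The same holds for each other strand. These subgroups are normal and their product is the pure braid group. So the pure braid group has bounded image, and its eigenvalues lie in $\mathcal O$.

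Every braid has a pure power, which proves the first assertion. Up to a root of unity, a link invariant has the form $\sum_c d_c\operatorname{tr}(\beta\mid\operatorname{Hom}(c,b_1\otimes\dots\otimes b_n))$ for a colour-preserving braid $\beta$. This proves the second. ∎

## 3. An integral form of a modular category

**Proposition 3.1.** *Let $\mathcal Z$ be modular. For all sufficiently large $K$, there is a split form of $\mathcal Z$ over $K$ with a non-full additive $O$-linear subcategory $\mathcal T$ satisfying the following.*

* **(T1)** *Every object is isomorphic to one of $\mathcal T$, and $\mathcal T(T,T')$ is a full $O$-lattice in $\operatorname{Hom}(T,T')$.*
* **(T2)** *$\mathcal T$ is closed under tensor products and duals. It contains the evaluations, coevaluations, braidings and inverse braidings.*
* **(T3)** *$\dim(\mathcal Z)\,e_T$ is a morphism of $\mathcal T$ for every $T\in\mathcal T$.*

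*Proof.* For simple $a,b\neq\mathbf 1$ and simple $c$, the spaces $\operatorname{Hom}(c,a\otimes b)$ and $\operatorname{Hom}(a\otimes b,c)$ are dual by composition. Let $E\cong E^*$ be the direct sum of all of them. The gauge group $G=\prod GL(\operatorname{Hom}(c,a\otimes b))$ acts on $E$.

A closed ribbon graph in $\mathbb R^3$, with simple colours and $k$ empty trivalent coupons, defines a tensor in $(E^*)^{\otimes k}\cong E^{\otimes k}$. Call it a *graph tensor*. Graph tensors are closed under tensor products and permutations. For $k=0$ they lie in $\mathcal O$, by Theorem A(1).

Contracting two slots joins the two coupons by three strands carrying $d_c\,e_{a\otimes b\otimes c^*}$. By (F4):

> $(*)$ A contraction of a graph tensor is $\dim(\mathcal Z)^{-1}$ times an $\mathcal O$-linear combination of graph tensors.

**Step 1: a closed orbit.** Let $x$ be the tuple of tensors giving the associator, its inverse and the braiding. Its components are multiples of graph tensors. Let $G_x$ be its stabilizer. It contains the central torus $G_0$ of elements $(\mu_a\mu_b/\mu_c)$, with $\mu_{\mathbf 1}=1$. We claim that $Gx$ is closed and that $G_x/G_0$ is finite.

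Suppose $\lambda$ is a one-parameter subgroup of $G$ and $x'=\lim_{t\to0}\lambda(t)x$ exists. Then $x'$ defines a semisimple monoidal category with the same fusion rules. Consider the $(\mathbf1,\mathbf1)$ entries of the associator of $a\otimes a^*\otimes a$ and of its inverse. Their product is gauge invariant and nonzero, so it remains nonzero at $x'$. Hence $x'$ is rigid and defines a fusion category.

Now $\lambda$ fixes $x'$, so it gives a homomorphism from $\mathbb C^\times$ to the autoequivalence group of that category. By (F3) this homomorphism is trivial, which means that $\lambda$ lies in $G_0$.

The Hilbert–Mumford criterion now shows that $Gx$ is closed. By Matsushima's theorem $G_x$ is reductive. All its one-parameter subgroups lie in the central torus $G_0$, so its identity component is $G_0$.

**Step 2: graph tensors span $(E^{\otimes k})^{G_x}$.** Elements of $G_x$ give ribbon autoequivalences, so they fix all graph tensors. Conversely, a $G_x$-invariant tensor defines an equivariant regular map $Gx\to E^{\otimes k}$. Since the orbit is closed and $G$ is reductive, this extends to an equivariant polynomial map on the ambient vector space. By the first fundamental theorem for general linear groups, its value at $x$ is a combination of contractions of copies of $x$ and identity tensors. Now apply $(*)$.

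**Step 3: integral coupons.** Choose a basis $f_1,\dots,f_r$ of $E$ adapted to its summands. Let $B=\operatorname{Sym}(E)^{\otimes r}$, graded by $\mathbf k\in\mathbb N^r$, and put $f^{\mathbf k}=f_1^{k_1}\otimes\dots\otimes f_r^{k_r}$.

Let $B_{\mathcal O}$ be the $\mathcal O$-span of the images in $B_{\mathbf k}$ of the tensors $(p\dim\mathcal Z)^{|\mathbf k|}\psi$, for all $\mathbf k$ and all graph tensors $\psi$ of degree $|\mathbf k|$. It is a graded $\mathcal O$-algebra, and by Step 2 it spans $B^{G_x}$.

A graph tensor $\varphi$ of degree $|\mathbf k|$ gives, by symmetrization, a $G_x$-invariant linear form $\bar\varphi$ on $B_{\mathbf k}$. The value of the graph with its coupons filled by the $f_i$ is $\bar\varphi(f^{\mathbf k})$. By $(*)$, and since $p^n/n!\in\mathcal O$, the form $\bar\varphi$ maps $B_{\mathcal O}\cap B_{\mathbf k}$ into $\mathcal O$.

Each $f^{\mathbf k}$ is an eigenvector of $G_0$, and $\bar\varphi(f^{\mathbf k})=0$ unless it is fixed. By Gordan's lemma, the fixed monomials form a monoid with finitely many generators $g_j$. Each $g_j$ is a root of $\prod_{\gamma\in G_x/G_0}(t-\gamma g_j)$, whose coefficients lie in $B^{G_x}$. After multiplying all the $f_i$ by a large power of $p$, these coefficients lie in $B_{\mathcal O}$.

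The algebra $B_{\mathcal O}[g_1,g_2,\dots]$ is then a finite $B_{\mathcal O}$-module. So averaging over $G_x/G_0$ maps it into $p^{-N}B_{\mathcal O}$ for some $N$. Therefore every closed graph with coupons among the $f_i$ has value in $p^{-N}\mathcal O$. Applying this to disjoint unions of copies of one graph shows that its value lies in $\mathcal O$.

**Step 4.** Take as objects of $\mathcal T$ the formal direct sums of tensor words in simple objects and their duals. Take as morphisms the matrices of $O$-linear combinations of ribbon graphs with coupons among the $f_i$. These span all morphisms over $K$. The trace pairing is nondegenerate and takes values in $O$ on them, so they form lattices. Properties (T2) and (T3) hold by construction and (F4). ∎

*Proof of Theorem A(2).* Let $\mathcal S\subset\operatorname{End}V(\Sigma)$ be the $O$-span of the operators defined by graphs in $\Sigma\times[0,1]$ with coupons in $\mathcal T$. The mapping class group normalizes $\mathcal S$.

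Graphs in a connected 3-manifold span the space of its boundary [Tu, Ch. IV], so $\mathcal S$ spans $\operatorname{End}V(\Sigma)$. Embed $\Sigma$ in $S^3$ as a Heegaard surface. Graphs in the two handlebodies span $V(\Sigma)$ and its dual. The corresponding matrix coefficients of $\mathcal S$ lie in $O$, up to one common factor. So $\mathcal S$ is an invariant lattice. ∎

## 4. Lattices in a modular category

We want to take sums, images, kernels, tensor products and duals of lattices, as one does for representations of a finite group. The category $\mathcal T$ is too small for this, so we enlarge it. In this section $\mathcal Z$ is the split form over $K$, taken to be a small category.

**Proposition 4.1.** *One can attach to each object $Y$ a set of "lattices in $Y$", and declare certain morphisms to be "integral" from one lattice to another, so that the following hold. Write $\Lambda\le\Lambda'$ if the identity is integral from $\Lambda$ to $\Lambda'$.*

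* **(L1)** *Integral morphisms are closed under composition and $O$-linear combinations. Every morphism becomes integral after multiplication by a power of $\pi$. The relation $\le$ is a partial order with joins $+$ and meets $\cap$. Each $T\in\mathcal T$ is a lattice in itself.*
* **(L2)** *There are images $q(\Lambda)$ under epimorphisms and preimages $i^{-1}(\Lambda)$ under monomorphisms. A morphism $g$ is integral on $q(\Lambda)$ if and only if $gq$ is integral on $\Lambda$, and dually.*
* **(L3)** *There is a real index $[\Lambda:\Lambda']$, additive in chains and in short exact sequences. It is positive if $\Lambda>\Lambda'$, and $[\pi^{-1}\Lambda:\Lambda]=\operatorname{FP}(Y)$.*
* **(L4)** *There is an associative, unital tensor product of lattices. It preserves integral morphisms, sums, images and preimages. Braidings and their inverses are integral. For $\Gamma$ in $W$,*
$$[\Lambda\otimes\Gamma:\Lambda'\otimes\Gamma]=\operatorname{FP}(W)[\Lambda:\Lambda'].$$
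* **(L5)** *Each $\Lambda$ has a dual $\Lambda^*$ in $Y^*$ for which evaluation and coevaluation are integral.*
* **(L6)** *Bounded monotone sequences converge for the metric $[\Lambda+\Lambda':\Lambda\cap\Lambda']$. All the operations are continuous, and integrality is a closed condition.*
* **(L7)** *$\dim(\mathcal Z)\,e_Y$ is integral from any lattice to itself.*

*Proof.* **Step 1: presentations.** A *presentation* $\Lambda$ of $Y$ is a diagram $T\supset Y_1\xrightarrow{q}Y$, with $T\in\mathcal T$ and $q$ an epimorphism. A *test functor* is a $K$-linear functor $H$ from $\mathcal Z$ to finite-dimensional vector spaces, together with $O$-lattices $H_O(T)\subset H(T)$ preserved by the morphisms of $\mathcal T$. An example is $\operatorname{Hom}(a,-)$ for $a\in\mathcal T$. Put
$$H(\Lambda)=q\big(H_O(T)\cap H(Y_1)\big).$$
This is an ordinary lattice in $H(Y)$.

Direct sums, images and preimages of presentations are defined in the evident way. They give sums, intersections and scalar multiples. Every $H$ carries these operations to the usual ones. Let $[\Lambda:\Lambda']_H$ be the signed length of $H(\Lambda)$ relative to $H(\Lambda')$.

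By semisimplicity, any $f:Y\to Y'$ is induced by a morphism $T\to T'$. So (T1) gives an $N$, independent of $H$, with $\pi^NfH(\Lambda)\subset H(\Lambda')$. In particular,
$$|[\Lambda:\Lambda']_H|\le N(\Lambda,\Lambda')\dim H(Y).\tag{2}$$

For $\Gamma=(S\supset W_1\xrightarrow{r}W)$, define
$$\Lambda\otimes\Gamma=(T\otimes S\supset Y_1\otimes W_1\to Y\otimes W).$$
This product is associative, and the braiding identifies $\Lambda\otimes\Gamma$ with $\Gamma\otimes\Lambda$.

We need a second product. The functor $H_\Gamma=H(-\otimes W)$, with the lattices $H(T\otimes\Gamma)$, is again a test functor. We have $H_\Gamma(\Lambda)=H(\Lambda\ltimes\Gamma)$, where
$$\Lambda\ltimes\Gamma=(q\otimes1)\big((T\otimes\Gamma)\cap(Y_1\otimes W)\big).$$
Thus $-\ltimes\Gamma$ preserves sums, images and preimages. Clearly $H(\Lambda\otimes\Gamma)\subset H(\Lambda\ltimes\Gamma)$. The inclusion may be strict. We now choose an index that does not see the difference.

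**Step 2: an extremal index.** Consider the pointwise limits $v(\Lambda,\Lambda')$ of nonnegative linear combinations of the functions $[\Lambda:\Lambda']_H$. Let $\mathcal V_0$ consist of those satisfying $v(\pi^{-1}\Lambda,\Lambda)=\operatorname{FP}(Y)$ for all $\Lambda$. This set is convex, and compact by (2). It contains $\sum_a\operatorname{FP}(a)[\,:\,]_{\operatorname{Hom}(a,-)}$, summed over simple $a$.

For a presentation $\Gamma$ of $W\ne0$, put
$$v_\Gamma(\Lambda,\Lambda')=v(\Lambda\ltimes\Gamma,\Lambda'\ltimes\Gamma)/\operatorname{FP}(W).$$
The map $v\mapsto v_\Gamma$ is a continuous affine self-map of $\mathcal V_0$. For $S\in\mathcal T$, the braiding gives $(H_\Gamma)_S\cong(H_S)_\Gamma$, so the maps for $S$ and $\Gamma$ commute. By the Markov–Kakutani theorem, the compact set
$$\mathcal V=\{v\in\mathcal V_0: v_S=v\text{ for all nonzero }S\in\mathcal T\}$$
is nonempty. It is stable under every map $v\mapsto v_\Gamma$.

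For each monomorphism $i:T'\to T$ of $\mathcal Z$ between objects of $\mathcal T$, put $\phi_i(v)=v(i^{-1}T,T')$. These numbers determine $v$, by additivity in the split sequence $0\to\ker q\to Y_1\to Y\to0$. Well-order the $i$ and maximize the $\phi_i$ successively on $\mathcal V$. By compactness, this gives a lexicographically largest element $v$, which we now fix.

**Step 3: $v_\Gamma=v$ for every $\Gamma$.** Suppose $v_\Gamma=v$ for some $\Gamma$. Let $0\to W'\to W\to W''\to0$ be exact with nonzero terms, and let $\Gamma',\Gamma''$ be the preimage and image of $\Gamma$. Consider
$$0\to H_{\Gamma'}(\Lambda)\to H_\Gamma(\Lambda)\to H_{\Gamma''}(\Lambda).\tag{3}$$
This sequence is exact for $\Lambda=i^{-1}T$. For $\Lambda=T'$ the last map is also onto. Hence
$$\operatorname{FP}(W)\phi_i(v)\le\operatorname{FP}(W')\phi_i(v_{\Gamma'})+\operatorname{FP}(W'')\phi_i(v_{\Gamma''}).\tag{4}$$

Suppose there is a first $i$ at which $v_{\Gamma'}$ or $v_{\Gamma''}$ differs from $v$. By maximality, both values there are at most $\phi_i(v)$, and one is smaller. This contradicts (4). So $v_{\Gamma'}=v_{\Gamma''}=v$. Every presentation is an image of a preimage of some $S\in\mathcal T$, so the claim follows.

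In particular, (4) is an equality. This says that the cokernel in (3) has $v$-length zero. Apply this to $\Lambda_1=T\cap Y_1$ and the epimorphism $S\cap W_1\to\Gamma$. It gives $v(\Lambda_1\ltimes\Gamma,\Lambda_1\otimes\Gamma)=0$. Taking images under $q\otimes1$ yields
$$v(\Lambda\ltimes\Gamma,\Lambda\otimes\Gamma)=0.\tag{5}$$

**Step 4: integral morphisms.** For $f:Y\to Y'$, define
$$\delta(f;\Lambda,\Lambda')=v(f\Lambda+\Lambda',\Lambda')\ge0,$$
where $f\Lambda+\Lambda'$ is the image of $\Lambda\oplus\Lambda'$. Call $f$ *integral* if $\delta=0$. The following relations hold for ordinary lattices, hence for $v$:
$$\delta(gf)\le\delta(g)+\delta(f),\qquad\delta(f+f')\le\delta(f)+\delta(f'),$$
$$\delta(g;q\Lambda,\Lambda')=\delta(gq;\Lambda,\Lambda'),\qquad\delta(g;\Lambda',i^{-1}\Lambda)=\delta(ig;\Lambda',\Lambda),$$
$$v(\Lambda,\Lambda')=\delta(\mathrm{id};\Lambda,\Lambda')-\delta(\mathrm{id};\Lambda',\Lambda).$$

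Identify presentations at distance zero for the pseudometric $\delta(\mathrm{id};\Lambda,\Lambda')+\delta(\mathrm{id};\Lambda',\Lambda)$, and take $v$ as the index. This gives (L1)–(L3). Property (L7) follows from (T3) and the naturality of $e$.

By (5), the two products now agree. Step 3 gives
$$\delta(f\otimes\mathrm{id};\Lambda\otimes\Gamma,\Lambda'\otimes\Gamma)=\operatorname{FP}(W)\,\delta(f;\Lambda,\Lambda').$$
So (L4) holds in the first variable, and by the braiding also in the second.

For (L5), let $Y_0=\ker q$ and $\Lambda^*=(T^*\supset(T/Y_0)^*\to Y^*)$. Evaluation on $\Lambda^*\otimes\Lambda$ is induced by that of $T$, so it is integral. The coevaluation of $T$, projected to $(T/Y_0)\otimes Y_1^*$, is that of $Y$. The lattices $\Lambda$ and $\Lambda^*$ are the preimages of the images of $T$ and $T^*$ in these two factors. So coevaluation is integral by (L4).

**Step 5: completion.** The displayed relations show that all the operations are Lipschitz. For duals, the zigzag identity gives
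$$\delta(\mathrm{id};\Lambda'^*,\Lambda^*)\le\operatorname{FP}(Y)^2\,\delta(\mathrm{id};\Lambda,\Lambda').$$
Define a *lattice* to be the limit of a Cauchy sequence of presentations lying between two fixed ones. All the relations above pass to limits. A bounded monotone sequence has monotone bounded index, so it is Cauchy. This gives (L6). ∎

## 5. Proof of Theorem B

First let $\mathcal A$ be spherical, and put $D=\dim\mathcal A$. Its Drinfeld center $\mathcal Z$ is modular. Let $F:\mathcal Z\to\mathcal A$ be the forgetful functor, and let $L$ be the image of $\mathbf1$ under its right adjoint. We recall the standard description of $L$ [DMNO, §3], [KB, §2].

The object $L$ is a commutative algebra with multiplication $m$, unit $u$ and trivial twist. It satisfies $\dim\operatorname{Hom}(\mathbf1,L)=1$ and $\dim L=D$. As an algebra, $F(L)=\bigoplus_XX\otimes X^*$. The category $\mathcal A$ is equivalent to that of right $L$-modules, with $F(Y)$ corresponding to $Y\otimes L$.

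Let $\varepsilon:L\to\mathbf1$ satisfy $\varepsilon u=1$. The pairing $\varepsilon m$ is nondegenerate, and its copairing $\kappa:\mathbf1\to L\otimes L$ satisfies $m\kappa=Du$. We take $K$ large enough to define all these morphisms.

The next lemma is a form of the projector of Kirillov and Ostrik [KO].

**Lemma 5.1.** *The endomorphism*
$$P_Y=(\mathrm{id}_Y\otimes m)(c_{L,Y}c_{Y,L}\otimes m)(\mathrm{id}_Y\otimes\kappa\otimes\mathrm{id}_L)$$
*of $Y\otimes L$ is $D$ times the projection of $F(Y)$ onto its trivial isotypic part.*

*Proof.* The module maps $m$ and $D^{-1}(\mathrm{id}\otimes m)(\kappa\otimes\mathrm{id})$ correspond to morphisms $\alpha:F(L)\to\mathbf1$ and $\beta:\mathbf1\to F(L)$. Here $\alpha$ is the projection onto the block $X=\mathbf1$. The map $\beta$ is an $F(L)$-linear section of $\alpha$, so it is the inclusion of that block.

By naturality of the half-braiding of $Y$, we have $P_Y/D=(\mathrm{id}\otimes\alpha)\sigma_{F(Y)}(\beta\otimes\mathrm{id})$, where $\sigma$ is the half-braiding of $L$. The $(X,X')$ component of $\sigma_W$ is a sum over a basis of $\operatorname{Hom}(X,W\otimes X')$. Its $(\mathbf1,\mathbf1)$ component therefore vanishes for simple $W\neq\mathbf1$, and it is the identity for $W=\mathbf1$. ∎

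### 5.1 The maximal order

For lattices in $L$, put $\Lambda\Lambda'=m(\Lambda\otimes\Lambda')$. This product is associative and commutative. Identify $L^*$ with $L$ through $\varepsilon m$. Then (L5) and the zigzag identities give
$$\Lambda'\le\Lambda^*\iff\varepsilon(\Lambda'\Lambda)\le\mathbf1,\qquad\Lambda^{**}=\Lambda.\tag{6}$$

An *order* is a lattice $R$ in $L$ such that $RR\le R$ and $u:\mathbf1\to R$ is integral. Orders exist: write $L\cong\mathbf1\oplus T$ and take $R_0=\mathbf1\oplus\pi^NT$ with $N$ large. The product of two orders is an order containing both.

For any order $R$, the morphism $D\varepsilon$ is the integral composite
$$R\to R\otimes R\otimes R^*\to R\otimes R^*\to\mathbf1.$$
So (6) gives $R\le D^{-1}R_0^*$ whenever $R\ge R_0$. Choose an increasing sequence of orders whose indices over $R_0$ tend to the supremum. By (L6) and (L3), its limit is an order containing every order.

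From now on $R$ is this largest order, and $\Omega=R^*$. An *ideal* is a lattice $J$ in $L$ with $RJ\le J$. Products and duals of ideals are ideals.

**Lemma 5.2.** *If $M\le R$ is an ideal with $M^2=M$, then $M=R$.*

*Proof.* Consider triples $(W,\Lambda_1,\Lambda_0)$, where $W$ is a left $L$-module and $\Lambda_0\le\Lambda_1$ are lattices in $W$ with $M\Lambda_1\le\Lambda_0$. Choose $N$ so that $\pi^Nu:\mathbf1\to M$ is integral. Then $\pi^N\Lambda_1\le\Lambda_0$, so every triple satisfies
$$[\Lambda_1:\Lambda_0]\le N\operatorname{FP}(W).\tag{7}$$
Also $M\Lambda_1=M^2\Lambda_1\le M\Lambda_0$, so $M\Lambda_1=M\Lambda_0$.

Let $\rho:W\otimes L\to W$ be the braiding followed by the action. Because $L$ is commutative, $\rho$ is a module map for the action on the first factor. Put $W'=\ker\rho$ and $\Lambda_i'=(\Lambda_i\otimes M)\cap W'$. This is again a triple.

The lattices $\Lambda_0\otimes M$ and $\Lambda_1\otimes M$ have the same image under $\rho$. With $\ell=\operatorname{FP}(L)$, properties (L3) and (L4) give
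$$[\Lambda_1':\Lambda_0']=\ell\,[\Lambda_1:\Lambda_0],\qquad\operatorname{FP}(W')=(\ell-1)\operatorname{FP}(W).$$
Start from $(L,R,M)$ and iterate $n$ times. Then (7) reads $\ell^n[R:M]\le N\ell(\ell-1)^n$. Letting $n\to\infty$ gives $[R:M]=0$. ∎

**Lemma 5.3.** *There is an ideal $\Omega^{-1}$ with $\Omega\,\Omega^{-1}=R$.*

*Proof.* Let $J$ be an ideal. By (6), $(JJ^*)^*$ is the largest lattice $\Lambda$ with $\Lambda J\le J$. It is therefore an order containing $R$, so it equals $R$. Thus $JJ^*=\Omega$, and $\Lambda J\le J$ implies $\Lambda\le R$.

Take $J=\Omega^2$ and put $J_0=\Omega(\Omega^2)^*$. Then $J_0\Omega=\Omega$, so $J_0\le R$. Choose $N$ with $\pi^N\Omega\le R$. The powers $J_0^n$ decrease and satisfy $J_0^n\ge\pi^NJ_0^n\Omega=\pi^N\Omega$. Their limit is an idempotent ideal, which equals $R$ by Lemma 5.2. Hence $J_0=R$, and we take $\Omega^{-1}=(\Omega^2)^*$. ∎

**Lemma 5.4.** *There is an $N$ such that $\Omega^n\le\pi^{-n-N}R$ for all $n\ge1$.*

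*Proof.* Let $S=\dim(\mathcal Z)\,\varepsilon(\Omega^n)$, a lattice in the unit object. Since $e_L=u\varepsilon$, property (L7) shows that $u:S\to\Omega^n$ is integral. Hence $S\otimes R\le\Omega^n$.

Put $I=\pi^nS\cap\pi^{-1}\mathbf1$. Then $I^{\otimes n}\le\pi^{n}\pi^{-(n-1)}S\le S$. So the ideal $J=I\otimes\Omega^{-1}$ satisfies $J^n\le R$. Then $R+J+\dots+J^{n-1}$ is an order, so $J\le R$. That is, $I\otimes R\le\Omega$. Applying $\varepsilon$ gives $I\le\varepsilon(\Omega)\le\mathbf1$.

For any lattices, $\Lambda\cap\pi^{-1}\Lambda'\le\Lambda'$ implies $\Lambda\le\Lambda'$. Indeed, if $\pi^{j+1}\Lambda\le\Lambda'$ with $j\ge0$, then $\pi^j\Lambda\le\Lambda\cap\pi^{-1}\Lambda'\le\Lambda'$, and we descend on $j$.

Therefore $\pi^nS\le\mathbf1$. By (6), $\pi^n\dim(\mathcal Z)\,\Omega^n\le\Omega$, and the lemma follows. ∎

### 5.2 Conclusion

Let $X$ be a simple object of $\mathcal A$, of dimension $d=\pm|X|$. Choose $T\in\mathcal T$ such that $X$ is a summand of $F(T)$, and put $Y=T\otimes T^*\otimes T$.

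On $F(Y)$, let $p_{12}$ and $p_{23}$ be the projections onto the trivial isotypic parts of the first two and the last two factors. They preserve the summand $X\otimes X^*\otimes X$. There $p_{12}p_{23}p_{12}=d^{-2}p_{12}$, by the zigzag identities. So $\Phi=D^2p_{12}p_{23}$ has the eigenvalue $\mu=(D/d)^2$.

By Lemma 5.1, $\Phi$ is a composite, on $Y\otimes L$, of braidings and two maps of the form $\mathrm{id}\otimes P$. The copairing $\kappa:\mathbf1\to R\otimes\Omega$ is integral. So for every ideal $J$, the map $\Phi$ is integral from $Y\otimes J$ to $Y\otimes\Omega^2J$. By Lemma 5.4, $\pi^{2n+N}\Phi^n$ is an integral endomorphism of $Y\otimes R$.

Restrict to the nonzero subobject $\ker(\Phi-\mu)$. By (L3), $\pi^{2n+N}\mu^n\in O$ for all $n$. Hence $\pi D/d\in\mathcal O$.

This holds for every sufficiently large $K$. Taking $K$ more and more ramified makes the valuation of $\pi$ tend to zero. So $D/d\in\mathcal O$. The prime and the isomorphism $\mathbb C\cong\overline{\mathbb Q}_p$ were arbitrary, so $D/d$ is an algebraic integer.

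For general $\mathcal A$, apply this to the spherical cover of $\mathcal A^{\boxtimes n}$. It shows that $2(\dim\mathcal A/|X|)^n$ is an algebraic integer for every $n$. Hence so is $\dim\mathcal A/|X|$.

In a pseudo-unitary category, $|X|=\operatorname{FP}(X)$. Finally, $\operatorname{Rep}H$ is pseudo-unitary for a semisimple quasi-Hopf algebra $H$ [ENO1, Proposition 8.24]. So $\dim H/\dim X$ is a rational algebraic integer. ∎

## 6. Proof of Theorem C

### Part (1)

Every braiding on a unitary fusion category is unitary [Ga]. So braids act diagonalizably, and all Galois conjugates of their eigenvalues have absolute value one. By Theorem A and Kronecker's theorem, the eigenvalues are roots of unity. The image of $B_n$ is thus a finitely generated torsion linear group. It is finite by Schur's theorem. ∎

### Part (2)

The *rank* of a morphism will mean the Frobenius–Perron dimension of its image. An object is *transparent* if its double braiding with every object is trivial.

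**Lemma 6.1.** *In a braided fusion category, let $U$ be the sum of all simple objects, and let $x$ be simple and not transparent. Let $W_N\subset x\otimes U^{\otimes N}$ be the subobject fixed by all pure braids that move only the strand $x$. Then $r_N=\operatorname{FP}(W_N)/\operatorname{FP}(x\otimes U^{\otimes N})$ tends to $0$.*

*Proof.* The sequence $r_N$ is nonincreasing, and $r_1<1$. Put $A=U^{\otimes N}$ and place $x$ between two copies of $A$. Let $f:W_N\to A\otimes x$ be the inclusion of the fixed subobject on the left. Let $g:x\otimes A\to Q$ be the quotient by the fixed subobject on the right. Then $W_{2N}$ embeds in the kernel of
$$h=(\mathrm{id}\otimes g)(f\otimes\mathrm{id}):W_N\otimes A\to A\otimes Q.$$

Write $f=\sum f_\alpha\otimes\alpha$ and $g=\sum g_\beta\otimes\beta$. Here $\alpha$ and $\beta$ run over bases of the spaces $\operatorname{Hom}(s,t\otimes x)$ and $\operatorname{Hom}(x\otimes t',s')$, for simple $s,t,s',t'$, and $f_\alpha,g_\beta$ are maps of multiplicity spaces.

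Since $x$ is simple, Frobenius reciprocity shows that the morphisms $(\mathrm{id}\otimes\beta)(\alpha\otimes\mathrm{id})$ are linearly independent. So each $f_\alpha\otimes g_\beta$ is a linear combination of boundedly many matrix blocks of $h$. Choosing $f_\alpha$ and $g_\beta$ of largest rank gives
$$\operatorname{rank}h\ge\eta\operatorname{FP}(W_N)\operatorname{FP}(Q),$$
with $\eta>0$ independent of $N$. Hence $r_{2N}\le r_N-\eta\,r_N(1-r_N)$, which forces $r_N\to0$. ∎

We show that property F implies pseudo-unitarity. This suffices, because property F is Galois invariant. Every conjugate of the algebraic integer $\dim\mathcal C$ then equals $\operatorname{FP}(\mathcal C)$, which is therefore an integer.

**Reduction.** De-equivariantize by the maximal Tannakian subcategory of the transparent objects. This preserves property F and the ratio $\dim/\operatorname{FP}$ [DGNO, §4]. So we may assume that the transparent objects form $\mathrm{Vec}$ or $\mathrm{sVec}$. In the second case, tensoring with the fermion fixes no simple object [ENO2, Proposition 2.6].

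Work in $\tilde{\mathcal C}$, which also has property F. Its transparent simple objects are $\mathbf1$, the negative lift $\chi$ of the unit, and possibly the two lifts $\psi$ and $\psi\otimes\chi$ of the fermion:

| object | dimension | self-braiding | twist |
|---|---|---|---|
| $\chi$ | $-1$ | $1$ | $-1$ |
| $\psi$ | $1$ | $-1$ | $-1$ |
| $\psi\otimes\chi$ | $-1$ | $-1$ | $1$ |

None of these three fixes a simple object. So for simple $a$, the transparent part of $a\otimes a^*$ is $\mathbf1$.

**Approximate adjoints.** Given a tensor word in simple objects, append $U^{\otimes N}$. Choose inner products on the multiplicity spaces that are invariant under the finite group of colour-preserving braid operators. Write $f\approx g$ if $\operatorname{rank}(f-g)=o(\operatorname{FP}(U)^N)$. This relation respects sums, products and adjoints.

For a consecutive subword $w$, let $E_w$ be the projection onto its transparent part. Average the braids that move $w$, as a cable, around the $N$ extra strands. The result is an orthogonal projection, and by Lemma 6.1 it is $\approx E_w$. So $E_w^\dagger\approx E_w$.

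**Positivity.** Let $w$ be a word in simple objects of positive dimension. Let $e$ be the idempotent on $w\otimes w^*$ given by evaluation followed by coevaluation, divided by $\dim w$. It is the product of the commuting projections $E$ of the nested central subwords, so $e^\dagger\approx e$.

Suppose $Q\ne0$ is an idempotent on $w$ with $Q^\dagger\approx Q$ on $w\otimes w^*\otimes U^{\otimes N}$. Then
$$(Qe)^\dagger(Qe)\approx eQe=\frac{\dim(\operatorname{im}Q)}{\dim w}\,e.$$
The left side is positive semidefinite. Its rank is that of $Qe\neq0$, a fixed positive multiple of $\operatorname{FP}(U)^N$. The scalar on the right can therefore be neither zero nor negative. So $\dim(\operatorname{im}Q)>0$.

**Conclusion.** Let $a,b,c$ be simple objects of positive dimension, and put $w_0=a\otimes b\otimes c^*$. The idempotent $E_{w_0}(1-\theta_{w_0})/2$ has image $Y=\chi^{\oplus m}\oplus\psi^{\oplus n}$ for some $m,n\geq0$. Braids act on $Y^{\otimes k}$ through the symmetric group. Let $Q_k$ be the projection of $w_0^{\otimes k}$ onto $\operatorname{Sym}^kY$. Twists and braids are unitary, so $Q_k^\dagger\approx Q_k$.

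Suppose $m>0$. Then every $Q_k$ is nonzero, so every $\operatorname{Sym}^kY$ has positive dimension. But the table gives
$$\sum_k\dim(\operatorname{Sym}^kY)\,t^k=(1+t)^{n-m},$$
and these coefficients are not all positive. So $m=0$.

Thus every simple summand of $a\otimes b$ has positive dimension. It follows that $X\mapsto|X|$ is a positive character of $K_0(\mathcal C)$, so it equals $\operatorname{FP}$. Hence $\mathcal C$ is pseudo-unitary. ∎

If a single simple object $X$ has finite braid images, then by cabling the subcategory it generates has property F [ABC]. So Theorem C(2) gives $\operatorname{FP}(X)^2\in\mathbb Z$. This is the "only if" half of Conjecture 1.1 of [RW].
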